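\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{clm}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The complexity of recognizing Haken manifolds]{Parallel families and the complexity\\ of recognizing Haken manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed orientable 3-manifold is large if it contains a two-sided incompressible surface of positive genus, and Haken if it is also irreducible. We prove that deciding whether a triangulated closed 3-manifold is large is NP-complete. The problem stays NP-hard on irreducible atoroidal rational homology spheres, so recognizing Haken manifolds is NP-hard. The main tool is a version of Hatcher's theorem on boundary slopes whose constants do not depend on the size of the manifold.
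\end{abstract}

\maketitle

Throughout, 3-manifolds are compact and orientable, and a {\it triangulation} is a collection of tetrahedra with faces identified in pairs. We use normal surfaces and group actions on trees freely. A closed connected 3-manifold is {\it large} if it contains a closed two-sided incompressible surface of positive genus, {\it Haken} if it is large and irreducible, and {\it atoroidal} if it contains no embedded incompressible torus. A properly embedded disk is {\it essential} if its boundary is essential in the boundary of the manifold. Actions on trees are simplicial and without inversions. A group has {\it property FA} if each of its actions on a tree has a fixed point~\cite{Serre}. The fundamental group of a large manifold splits nontrivially, so it does not have property FA.

In 1984 Jaco and Oertel~\cite{JO} gave an algorithm that decides whether an irreducible 3-manifold is Haken. As far as we know, the complexity of this problem has remained open. We determine it:

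\begin{theorem}
\label{thm:main}
Deciding whether a triangulated closed 3-manifold is large is NP-complete. The problem remains NP-hard on irreducible atoroidal rational homology spheres. In particular, deciding whether a triangulated closed 3-manifold is Haken is NP-hard.
\end{theorem}

Membership in NP is stated for largeness because we do not certify irreducibility. Most of the work is in the reduction:

\begin{theorem}
\label{thm:reduction}
There is a polynomial time algorithm that converts a Boolean formula $\Phi$ into a triangulated irreducible atoroidal rational homology sphere $M$ with the following properties. If $\Phi$ is satisfiable, then $M$ is Haken. If $\Phi$ is not satisfiable, then $\pi_1(M)$ has property FA.
\end{theorem}

A manifold is typically shown to be non-Haken by listing normal surfaces and compressing all of them, as in~\cite{BRT}. Since unsatisfiability is coNP-complete, Theorem~\ref{thm:reduction} shows that short proofs should not be expected in general:

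\begin{cor}
Unless $\mathrm{NP}=\mathrm{coNP}$, there is no system of polynomial time verifiable certificates for an irreducible closed 3-manifold being non-Haken.
\end{cor}

The theorem can also be read as a statement about groups:

\begin{cor}
Deciding from a triangulation of a closed 3-manifold whether its fundamental group has property FA is coNP-hard.
\end{cor}

We recall a decomposition used by Ichihara, Kobayashi and Rieck~\cite{IKR}. However heavy a normal surface is, it consists of a few parallel families and a small remainder, and only the remainder has to be estimated. In Section~\ref{sec:NP} we use their decomposition to certify largeness. In Section~\ref{sec:filling} we split a normal surface into a controlled part and a possibly heavy part, separately in each piece of a manifold cut along pairs of pants, and obtain a uniform Dehn filling theorem. This is what lets us exclude incompressible surfaces of all genera with polynomially many tetrahedra.

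\begin{remark}
The closest earlier work is the following.
\begin{enumerate}
\item NP-hardness is known for knot genus in a 3-manifold (Agol, Hass and Thurston~\cite{AHT}), for Heegaard genus (Bachman, Derby-Talbot and Sedgwick~\cite{BDS}), and for finding a nonorientable surface of given genus (Burton, de Mesmay and Wagner~\cite{BMW}). In these problems the genus is part of the input, so surfaces of higher genus can be ignored. Embeddability in $S^3$ is also NP-hard~\cite{MRST}, as are some combinatorial problems about normal surfaces~\cite{BH}.
\item Agol~\cite{Agol} and Li~\cite{Li} construct non-Haken manifolds of large Heegaard genus and of large Heegaard distance by twisting along curves in level surfaces. They choose the twisting numbers with Hatcher's finiteness theorem for boundary slopes~\cite{Hatcher}. We borrow this scheme, and our sweeps are modelled on Agol's paths of pants decompositions. General normal surface estimates~\cite{HLP,JS} would call for exponentially many twists, which a polynomial reduction cannot afford. Proposition~\ref{pro:filling} removes this obstacle.
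\item Lackenby~\cite{Lackenby} proves that having incompressible boundary is in NP, and shows how to compute the $I$-bundle between parallel normal disks efficiently. Membership in NP in Theorem~\ref{thm:main} follows fairly directly from his work and may be known to experts. Baroni~\cite{Baroni} proves that fiberedness is in NP.
\end{enumerate}
\end{remark}

\section{Setting up the proof of Theorem~\ref{thm:reduction}: Dehn filling}
\label{sec:filling}

Given an action on a tree, an element or subgroup is {\it elliptic} if it fixes a point. A connected subspace of a manifold is elliptic if the image of its fundamental group is. The shortest segment between two disjoint subtrees is their {\it bridge}.

Fix a triangulated pair of pants $\Pi$ with three vertices, one on each boundary circle. A {\it block} is an oriented triangulated 3-manifold whose boundary is divided into disjoint copies of $\Pi$ and annuli. Each annulus consists of two triangles. It either joins two boundary circles of pants, or has its two boundary circles identified to form a torus. The boundary circles of the annuli are single edges, called {\it longitudes}.

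Let $\cB$ be a finite set of blocks. A connected oriented manifold $E$ is {\it assembled from $\cB$} if it is obtained from copies of members of $\cB$ by gluing all their pants in pairs, using the identity of $\Pi$. Then $\del E$ consists of tori, and the $i$th torus is a cyclic chain of $d_i\geq 1$ annuli.

Orient the longitudes on the $i$th torus coherently, and let $\ell_i$ be their class. Write each annulus as the unit square with its vertical sides identified, positively oriented as a part of $\del E$, with the longitudes pointing to the right. We can do this so that its two interior edges are $p$, from $(0,0)$ to $(0,1)$, and $q$, from $(1,0)$ to $(0,1)$. The edges $p$ form a loop $m_i$. Given integers $n=(n_i)$, let $E(n)$ be the result of filling each torus along $m_i-n_i\ell_i$. In $E(n)$ the longitude $\ell_i$ is homotopic to the core of the $i$th solid torus.

For an oriented triangle $\sigma$ with edges $e_1,e_2,e_3$ in cyclic order, and two functions $w,w'$ on its edges, put
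$$\omega_\sigma(w,w')=\sum_{j \bmod 3}\big(w(e_j)w'(e_{j+1})-w(e_{j+1})w'(e_j)\big).$$
For an oriented triangulated surface $R$, let $\omega_R$ be the sum of these forms over its triangles. We evaluate $\omega_R$ on normal curves and surfaces through their edge weights. Part~(1) below is Hatcher's lemma~\cite{Hatcher} in normal coordinates; compare~\cite{JS}.

\begin{lemma}
\label{lem:omega}
The following hold:
\begin{enumerate}
\item If $G,G'$ are normal surfaces in a block $b$ which together use at most one quadrilateral type in each tetrahedron, then $\omega_{\del b}(G,G')=0$.
\item If $z,z'$ are closed normal 1-manifolds in $\Pi$, then $\omega_\Pi(z,z')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Interior triangles cancel, so $\omega_{\del b}$ is the sum of $\omega_{\del\Delta}$ over the tetrahedra $\Delta$ of $b$. Consider two normal disk types in $\Delta$ that are not distinct quadrilateral types. Some transposition of the vertices preserves both. It reverses the orientation of $\del\Delta$, so $\omega_{\del\Delta}$ vanishes on the pair. This proves~(1).

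For~(2), every closed normal curve in $\Pi$ is peripheral, so $z$ and $z'$ can be made disjoint by a normal isotopy. For an oriented edge $e$, count the pairs consisting of a point of $z\cap e$ and a point of $z'\cap e$, with sign $+$ if the point of $z$ comes first and $-$ otherwise. Checking one pair of disjoint normal arcs at a time, we see that $\omega_\sigma(z,z')$ is the sum of these counts over the edges of $\del\sigma$. Interior edges cancel, and boundary edges carry no points.
\end{proof}

\begin{pro}
\label{pro:filling}
For every finite set of blocks $\cB$ there is a constant $K$ with the following property. If $E$ is assembled from $\cB$ and $n_i>Kd_i$ for all $i$, then the cores of the filling solid tori are elliptic in every action of $\pi_1(E(n))$ on a tree.
\end{pro}

\begin{proof}
Fix an action, and let $x_i\geq0$ be the translation length of $\ell_i$. Implied constants below depend only on $\cB$.

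We first construct a normal surface, in the manner of Dunwoody~\cite{Dunwoody}. Map the vertices of the universal cover of $E$ equivariantly to vertices of the tree. The stabilizer of a boundary component over the $i$th torus acts through the cyclic group generated by a conjugate of $\ell_i$. So we may send the vertices of that component into the axis of this element or, if $x_i=0$, to a single fixed vertex. In each tetrahedron take one normal disk for each edge of the tree that separates the images of its four vertices, with the type given by this separation. Two edges of a tree cannot give distinct quadrilateral types. The matching equations hold because the arcs in a triangle are determined by the images of its three vertices. We obtain a normal surface $G\subset E$ whose weight on an edge is the distance between the images of its endpoints.

Consider an annulus $A$ in the $i$th torus, and write $x_A=x_i$. Orient the axis so that $\ell_i$ translates it by $+x_i$, and let $t_A$ be the signed displacement along the edge $p$ of $A$. If $x_i=0$, put $t_A=0$. The weights of $G$ on the longitudes, on $p$ and on $q$ are $x_A$, $|t_A|$ and $|t_A-x_A|$. Since $m_i-n_i\ell_i$ is trivial in $E(n)$, the numbers $t_A$ on the $i$th torus add up to $n_ix_i$. Hence
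\begin{equation}
\label{eq:twist}
\sum_A t_Ax_A=\sum_i n_ix_i^2.
\end{equation}

For a block $b$ of $E$, let $x_b$ be the sum of the $x_A$ over its annuli. Write $G\cap b$ as a sum of fundamental normal surfaces of $b$; these come from a finite list depending only on $\cB$. Let $G_b'$ be the sum of the terms that meet a longitude, and $G_b''$ the sum of the others. There are at most $2x_b$ terms in $G_b'$, so all its weights are $O(x_b)$. The part $G_b''$ may be arbitrarily heavy, but its boundary consists of parallel families of closed curves in the pants and annuli. By Lemma~\ref{lem:omega}~(1),
\begin{equation}
\label{eq:zero}
\sum_b\omega_{\del b}(G_b'',G)=0.
\end{equation}
We estimate the contributions to this sum.

Consider a pair of pants $\Pi$ between blocks $b$ and $c$, possibly equal. Its two sides induce opposite orientations, so together they contribute
$$\omega_\Pi(G_b''-G_c'',\,G_b'+G_b'').$$
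By Lemma~\ref{lem:omega}~(2) we may drop the last $G_b''$. On $\Pi$ we have $G_b''-G_c''=G_c'-G_b'$. So the contribution is $O(x_b^2+x_c^2)$.

Next consider an annulus $A$ of $b$. Here $G_b''$ consists of $k$ copies of the core of $A$, and comparing weights on $p$ gives $k=|t_A|+O(x_b)$. In both triangles of $A$ the cyclic order of the edges is longitude, $q$, $p$. So the contribution is
$$2k\big(|t_A|-|t_A-x_A|\big).$$
The bracket has absolute value at most $x_A$. It equals $x_A$ if $t_A\geq x_A$, and $-x_A$ if $t_A\leq0$. In the remaining case $|t_A|<x_A$. Thus the contribution is always $2t_Ax_A+O(x_b^2)$.

A block has boundedly many pants and annuli. So \eqref{eq:twist} and~\eqref{eq:zero} give
$$\sum_i n_ix_i^2\leq K\sum_A x_A^2=K\sum_i d_ix_i^2$$
for a constant $K$ depending only on $\cB$. If $n_i>Kd_i$ for all $i$, then every $x_i$ is zero.
\end{proof}

\section{Setting up the proof of Theorem~\ref{thm:reduction}: sweeps and clauses}
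\label{sec:sweeps}

Proposition~\ref{pro:filling} makes curves elliptic. We now use polynomially many curves to make a whole surface elliptic.

Let $W$ be a connected oriented surface of genus $g\geq1$ with nonempty boundary, and let $N=1-\chi(W)$. A {\it flag} is a chain of subsurfaces $W_0\subset W_1\subset\dots\subset W_N=W$, taken up to isotopy, of the following form. The surface $W_0$ is a disk, and $W_k$ is obtained from $W_{k-1}$ by attaching a band. The $k$th band {\it joins} two boundary circles if $k$ is even and $k\leq2g$; otherwise it {\it splits} one circle into two. Each band after the first is attached to circles created by the previous band. The curves $\del W_k$, $k\geq1$, form a pants decomposition of $W$. We always include the peripheral curves in a pants decomposition.

For $1\leq k<N$, slide the feet of the bands so that $W_k=W_{k-1}\cup u$ and $W_{k+1}=W_{k-1}\cup u\cup v$, where $u$ and $v$ are disjoint bands attached to $W_{k-1}$ in one of three positions:
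\begin{enumerate}
\item For a split followed by a join, the four feet alternate on one circle.
\item For a join followed by a split, $u$ and $v$ run between the same two circles.
\item For two splits, the four feet lie on one circle and do not alternate. The next band, if any, is attached to the circle that runs along both $u$ and $v$.
\end{enumerate}
Replacing $W_k$ by $W_{k-1}\cup v$ gives another flag. We call this a {\it switch at $k$}. A {\it sweep} is a sequence of switches at $1,2,\dots,N-1$, in this order.

\begin{lemma}
\label{lem:sweep}
Let $\pi_1(W)$ act on a tree. Suppose that all the curves of all the flags in a sequence of $N-1$ sweeps are elliptic. Then $W$ is elliptic.
\end{lemma}

\begin{proof}
Consider a switch at $k$, and suppose that $W_{k-1}\cup u$ and $W_{k-1}\cup v$ are elliptic. We show that $W_{k+1}$ is elliptic.

Let $\Gamma=\pi_1(W_{k-1})$, and write $u,v$ also for the generators given by the bands. Suppose that the fixed sets of $\langle\Gamma,u\rangle$ and $\langle\Gamma,v\rangle$ are disjoint. Their bridge is fixed by $\Gamma$. Hence every element of $\Gamma u^{\pm1}\Gamma$ fixes the initial point of the bridge and moves its first edge. Likewise every element of $\Gamma v^{\pm1}\Gamma$ fixes its terminal point and moves its last edge. A cyclically alternating product of such elements is not elliptic, because successive translates of the bridge line up to form an axis. But in each of the three positions some circle of $\del W_{k+1}$ runs alternately along $u$ and $v$. This is a contradiction.

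Let $U(r,k)$ be the $k$th subsurface after $r$ sweeps. The annuli $U(r,1)$ are elliptic. In sweep $r+1$, the switch at $k$ replaces $U(r,k)$ by $U(r+1,k)$ inside $U(r,k+1)$. By induction on $k$, the surface $U(r,k)$ is elliptic whenever $r+k\leq N$. This includes $U(0,N)=W$.
\end{proof}

A {\it move} between pants decompositions is a switch or an {\it A-move}; the latter replaces the curve inside a four-holed sphere by one that meets it twice. A move changes curves only inside its {\it support}, which is a one-holed torus, a two-holed torus or a four-holed sphere. Up to homeomorphism there are finitely many possibilities for the support with its old and new curves.

Let $\cP_0,\dots,\cP_r$ be pants decompositions related by moves. Their {\it stack} is $W\times[0,r]$, with $\cP_i$ drawn on level $i$, and with a vertical annulus between consecutive copies of each curve that the move does not replace. Its {\it link} has one component for each resulting chain of curves and annuli.

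A {\it twisting surgery} on a curve in a surface is a Dehn surgery whose slope meets the surface framing once. It amounts to regluing along the surface by a power of a Dehn twist. So after twisting surgeries on its link a stack is again a product. In the new product structure $\cP_i$ becomes $\tau_0\cdots\tau_i(\cP_i)$, where $\tau_j$ is a product of twists about curves of $\cP_j$, and these curves are homotopic to cores of the surgeries. Since $\tau_i$ preserves $\cP_i$, the pair $(\cP_{i-1},\cP_i)$ is replaced by its image under the single homeomorphism $\tau_0\cdots\tau_{i-1}$. Thus sweeps remain sweeps, and Lemma~\ref{lem:sweep} gives:

\begin{lemma}
\label{lem:stack}
Perform any twisting surgeries on the link of a stack containing $N-1$ consecutive sweeps. In any action in which the cores are elliptic, the resulting product is elliptic.
\end{lemma}

We next construct the handlebody that will represent a clause. Let $S$ be a 16-gon with its corners truncated and opposite sides identified orientably, so that $S$ has genus four and one boundary circle. For $j$ modulo $8$, the arcs cutting off corners $j$ and $j+8$ form a simple closed curve $\beta_j$. Let $B_0$ be the union of the $\beta_j$ with $j$ even, and $B_1$ the union of those with $j$ odd. Each is a multicurve.

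In the interior of $S\times I$, where $I=[0,1]$, place the following in order of increasing height: $B_0$, then $B_1$, and then the link of a stack of seven sweeps. Call the resulting link $L_Z$. Choose a nonseparating curve $a\subset S\times\{0\}$ that crosses every component of $B_0$ essentially.

Twisting surgeries on the stack act on the top of $S\times I$ by a map $f=\tau_0\cdots\tau_r$. Each $\tau_j$ fixes a vertex of the curve complex of $S$ that does not depend on the surgeries. Hence $f$ moves a base vertex by a distance bounded independently of the surgeries. The curve complex has infinite diameter~\cite{MM}, and the mapping class group has finitely many orbits of vertices. So we can choose disjoint one-holed tori $T^1,\dots,T^4\subset S\times\{1\}$ and nonseparating curves $c^j\subset T^j$ with the following property. For every such $f$, and for each of the eight curves $c\in\{c^j,\del T^j\}$, the curve $f(c)$ crosses every component of $B_1$ essentially. Extend $a$ and these eight curves to a pants decomposition of $\del(S\times I)$.

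We can now fix the set $\cB$. Take the following manifolds:
\begin{enumerate}
\item A pair of pants times $I$.
\item The support of a move times $I$, with its old curves on the bottom and its new curves on the top.
\item The exterior of $L_Z$ in $S\times I$.
\end{enumerate}
The annuli of these blocks are neighborhoods of the marked boundary curves and, in the first two cases, the vertical boundary annuli. The longitudes on $L_Z$ are given by the level surfaces. Up to isotopy, there are finitely many ways to identify the boundary pants with $\Pi$. For each of them, and for each orientation, extend to a triangulation that makes the manifold a block. Let $\cB$ be the resulting finite set and $K$ the constant of Proposition~\ref{pro:filling}.

\begin{lemma}
\label{lem:Z}
There are twisting surgeries on $L_Z$, with $n_i>K$ in each corresponding member of $\cB$, whose result $Z\cong S\times I$ satisfies:
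\begin{enumerate}
\item $Z$ is elliptic in every action in which the cores are elliptic.
\item For each $c\in\{c^j,\del T^j\}$, every essential disk in $Z$ meets $a\cup c$ in at least three points.
\end{enumerate}
\end{lemma}

\begin{proof}
First choose the surgeries on the stack, with $n_i>K$. This determines $f$, and~(1) follows from Lemma~\ref{lem:stack}.

Now twist $k$ times about each $\beta_j$, in the direction that increases $n_i$. Use the product structure of a level between $B_0$ and $B_1$. As $k\to\infty$, the curve $a$ converges projectively to a weighted multicurve with support $B_0$, and $c$ to one with support $B_1$. Put $a$ and $c$ in minimal position with the sides of the 16-gon. For large $k$, every corner is then cut off by at least three arcs of $a$ or by at least three arcs of $c$. Fix such a $k$, large enough that also $n_i>K$.

Cut $Z$ along the vertical disks over the sides of the 16-gon. We get a ball with sixteen spots on its boundary, arranged in a cycle. Every arc of $a\cup c$ joins two different spots, and consecutive spots are joined by at least three arcs.

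We finish with Whitehead's argument~\cite{Whitehead}. Suppose that an essential disk $D$ meets $a\cup c$ at most twice, and choose such a disk whose boundary meets the vertical disks minimally. We may remove closed curves of intersection. If $D$ misses the vertical disks, then $\del D$ separates the spots, and so crosses three arcs. Otherwise an outermost subdisk of $D$ gives a subarc of $\del D$ from a spot to itself. The other fifteen spots form a path with triple edges, so they all lie on one side of this subarc. Hence $\del D$ forms a bigon with the spot; take an innermost one. An arc of $a\cup c$ that enters the bigon from the spot must leave through $\del D$. So removing the bigon does not increase the intersection with $a\cup c$, which contradicts minimality.
\end{proof}

The set $\cB$, the constant $K$ and the handlebody $Z$ are now fixed, independently of any formula. We also need a standard test for incompressibility.

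\begin{lemma}
\label{lem:glue}
Cut a 3-manifold $V$ into pieces along disjoint two-sided properly embedded surfaces with boundary, called walls, none of which is a disk. Suppose that the walls are $\pi_1$-injective in the pieces, and that no essential disk in a piece meets the walls in the empty set or in a single arc. Then $\del V$ is incompressible. If the pieces are irreducible, so is $V$.
\end{lemma}

\begin{proof}
Take an essential disk $D\subset V$ that meets the walls minimally. An innermost disk argument shows that there are no closed curves of intersection. If there are arcs, then the boundary of an outermost subdisk bounds a disk in the boundary of its piece. This disk contains no boundary circle of a wall, so the outermost arc is inessential in its wall. Surgery of $D$ along an outermost half disk of that wall gives two disks with fewer intersections, and one of them is essential. So $D$ misses the walls. Then $\del D$ bounds a disk in the boundary of a piece. That disk contains no wall, so it lies in $\del V$, a contradiction. The last statement holds because the walls are incompressible.
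\end{proof}

The hypothesis on a piece holds for $R\times I$, when $\chi(R)<0$ and the walls are the annuli $\del R\times I$.

\section{Proof of Theorem~\ref{thm:reduction}}
\label{sec:reduction}

We start by putting the formula in a convenient form. A clause is {\it positive} if none of its literals is negated, and {\it negative} if all of them are.

\begin{lemma}
\label{lem:SAT}
A formula can be converted in polynomial time into an equisatisfiable nonempty conjunction of positive and negative clauses, each with between one and four literals, possibly repeated. The number of variables is even, and each variable occurs exactly twice positively and once negatively.
\end{lemma}

\begin{proof}
By Tovey~\cite{Tovey} we may start with clauses of two or three literals in which each variable occurs at most three times. Repeatedly delete the clauses containing a variable that occurs with only one sign. Then add a clause $z\vee\neg z$, with $z$ new. Every occurrence of a literal is now complementary to one or two others.

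Take the occurrences as the new variables, and read ``false'' as ``selected''. For each old clause, a negative clause says that one of its occurrences is selected. For each complementary pair, a positive clause says that the two are not both selected. This preserves satisfiability. If a new variable lies in only one positive clause, write it there twice. Finally, take two copies of the formula with disjoint variables.
\end{proof}

Let $\Phi$ be as in the lemma, with $\nu$ variables, $m_+$ positive clauses and $m_-$ negative clauses. For each sign, let $P_\pm$ be a connected oriented surface of genus $g_\pm\geq1$ with one boundary circle for each clause of that sign. For each clause $C$ take a copy $Z_C$ of $Z$, and glue a neighborhood of $a\subset\del Z_C$ to the corresponding annulus of $\del P_\pm\times I$. Call the resulting oriented manifolds $Y_+$ and $Y_-$.

To the $j$th literal of $C$ we assign a {\it slot} in $\del Z_C$. It is the one-holed torus $T^j$ if $C$ is positive, and the curve $c^j$ if $C$ is negative.

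For each variable $x$, glue its two slots in $\del Y_+$ to each other, reversing orientation and matching their curves $c^j$. Call the result $X$. The two slots become a properly embedded one-holed torus $T_x\subset X$, and we put $e_x=\del T_x$. The surface $\del X$ cut along the curves $e_x$ is connected, and so is $\del Y_-$ cut along its slots. Both have $2\nu$ boundary circles. Moreover,
$$\chi(X)=2-2g_+-8m_++\nu,\qquad \chi(Y_-)=2-2g_--8m_-.$$
Since $\nu$ is even, we can choose $g_\pm$, of size linear in $\Phi$, to make these equal. The two cut surfaces are then copies of one surface $H$.

\begin{pro}
\label{pro:M}
In polynomial time one can construct a triangulation of a manifold $M=X\cup_{\del}Y_-$ in which each $e_x$ is glued to the negative slot of $x$, and for which $H$ and all the $Z_C$ are elliptic in every action of $\pi_1(M)$ on a tree.
\end{pro}

\begin{proof}
Choose pants decompositions of $P_\pm$. Together with those of the surfaces $\del Z_C$, they give pants decompositions $\cP_+$ and $\cP_-$ of the two copies of $H$.

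Up to homeomorphism respecting the labels of the boundary circles, a pants decomposition is determined by its dual trivalent graph. We can pass between any two such graphs by polynomially many A-moves, found in polynomial time. Indeed, cut the edges outside a spanning tree in each graph, and label the resulting pairs of leaves in the same way. Two trivalent trees with the same labelled leaves are related by quadratically many such moves: make each a caterpillar, and then sort the leaves.

Start at $\cP_+$ and pass by A-moves to the decomposition of a flag. Perform $-\chi(H)$ sweeps. Then pass by A-moves to a decomposition whose labelled graph is that of $\cP_-$. Insert the stack of these moves between $X$ and $Y_-$, with the annuli over $\del H$ identified in pairs so as to join each $e_x$ to the negative slot of $x$.

In this closed manifold, consider the union of all the pants curves, the vertical annuli of the stack, and the vertical annuli over the pants curves of $P_\pm$. A sweep replaces every nonperipheral curve. So the only chains of annuli that cross the whole stack are those over the $e_x$, and these miss $P_\pm\times I$. Therefore each component of the union is a curve or an annulus. Remove a solid torus neighborhood of each component, and remove the surgery solid tori from each $Z_C$. Call the result $E$.

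The pants in the levels of the stack and in the $T_x$ cut $E$ into polynomially many blocks of the three kinds in $\cB$. A gluing of two pants is determined up to isotopy by orientations and by the matching of their boundary circles. Thus $E$ is assembled from $\cB$, and its triangulation can be read off from the sequence of graphs.

Refill the tori inside the $Z_C$ as in Lemma~\ref{lem:Z}, and fill every other torus with $n_i=\lfloor Kd_i\rfloor+1$. Let $M=E(n)$. Each filling takes $O(n_i+d_i)$ tetrahedra: layer $n_i$ tetrahedra on one annulus, so that the filling slope becomes a loop of edges, and then attach the product of a circle and a $d_i$-gon. So the construction runs in polynomial time.

All the fillings are twisting surgeries. Outside the $Z_C$ they change only the gluings along the $T_x$ and along levels of the stack, and they do so by twists about pants curves. Hence $M$ has the stated form, for some choice of the gluings of the positive slots. By Proposition~\ref{pro:filling} all cores are elliptic in every action. Now apply Lemmas~\ref{lem:stack} and~\ref{lem:Z}~(1).
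\end{proof}

\begin{clm}
\label{clm:yes}
If $\Phi$ is satisfiable, then $M$ is Haken and $H$ is $\pi_1$-injective in $M$.
\end{clm}

\begin{proof}
Fix a satisfying assignment. Let $M_-$ be the union of $Y_-$ with product neighborhoods $T_x\times I\subset X$, for all false $x$. Let $M_+$ be the closure of the complement. Thus $M_+$ is $Y_+$ with only the slots of the true variables glued. The common boundary $F$ is a connected surface, and $H$ is $\pi_1$-injective in $F$.

Cut $M_+$ along $\del P_+\times I$ and along the $T_x$ with $x$ true. Cut $M_-$ along $\del P_-\times I$ and along the annuli $\del T_x\times I$ with $x$ false. The pieces are $P_\pm\times I$, the $T_x\times I$, and the $Z_C$. Since $C$ is satisfied, $Z_C$ has a wall at $a$ and a wall at one of its slots at least. Let $c$ be the curve $\del T^j$ or $c^j$ of that slot. A disk that meets the walls in at most one arc can be made to meet $a\cup c$ at most twice, so it is inessential by Lemma~\ref{lem:Z}~(2).

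By Lemma~\ref{lem:glue}, both $M_\pm$ are irreducible with incompressible boundary. Hence $F$ is incompressible and $M$ is irreducible.
\end{proof}

The converse rests on two properties of $Y_\pm$.

\begin{clm}
\label{clm:Y}
Let $Y$ be $Y_+$ or $Y_-$.
\begin{enumerate}
\item In an action of $\pi_1(Y)$ in which $H$ and all the $Z_C\subset Y$ are elliptic, $Y$ is elliptic.
\item For each clause $C$ of $Y$, let $H_C\subset\del Y$ be the union of $H$ and the slots of $C$. Then $\pi_1(H_C)\to\pi_1(Y)$ is onto.
\end{enumerate}
\end{clm}

\begin{proof}
Write $P$ for $P_\pm$. By a {\it lift} we mean a component of a preimage. In the universal cover of $Y$, choose a lift $\wt P\times I$ and, for each clause $C$, a lift $\wt Z_C$ that meets it along a strip. The stabilizers of these lifts generate $\pi_1(Y)$. Let $\wt H_0$ and $\wt H_1$ be the lifts of $H$ containing $\wt P\times\{0\}$ and $\wt P\times\{1\}$.

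On the two sides of the strip in $\del\wt Z_C$ lie two lifts of $(S\setminus a)\times\{0\}$, one in $\wt H_0$ and one in $\wt H_1$. Let $\Gamma_C$ be the stabilizer of the first, and let $b_C$ carry the first to the second. Since $a$ is nonseparating, such an element exists, and $\Gamma_C$ and $b_C$ generate the stabilizer of $\wt Z_C$. Note that $\Gamma_C$ preserves $\wt H_0$ and that $b_C\wt H_0=\wt H_1$.

For~(1), assign equivariantly to each lift of $H$ a point fixed by its stabilizer. Let $h_0,h_1$ be the points of $\wt H_0,\wt H_1$, and let $y$ be the midpoint of $[h_0,h_1]$. The stabilizer of $\wt P$ fixes $h_0$ and $h_1$, and hence $y$. Let $z$ be fixed by the stabilizer of $\wt Z_C$. Then $b_C$ maps $[z,h_0]$ onto $[z,h_1]$. These segments have equal length, so they diverge at $y$, and $b_C$ fixes $y$. The group $\Gamma_C$ fixes $[z,h_0]$, so it fixes $y$ too. Thus $\pi_1(Y)$ fixes $y$.

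For~(2), the surface $H_C\cap\del Z_C$ is connected and contains $S\times\{1\}$. So its preimage in $\wt Z_C$ is connected, and $\wt H_0$ and $\wt H_1$ lie in one lift of $H_C$. The stabilizer of this lift contains the stabilizer of $\wt P$, as well as $\Gamma_{C'}$ and $b_{C'}$ for every clause $C'$. Hence it is all of $\pi_1(Y)$.
\end{proof}

\begin{clm}
\label{clm:no}
Suppose that $\pi_1(M)$ acts on a tree without a fixed point. Then $\pi_1(Y_+)$ and $\pi_1(Y_-)$, based at a point of $H$, have nonempty disjoint fixed sets, and $\Phi$ is satisfiable.
\end{clm}

\begin{proof}
The fixed sets are nonempty by Proposition~\ref{pro:M} and Claim~\ref{clm:Y}~(1). Let $d$ be the distance between them, and choose a pair of points realizing it.

Cut the universal cover of $M$ along the preimages of $\del X$ and of the $T_x$. The pieces are lifts of $Y_+$ and $Y_-$. Translating the chosen points, we assign to each piece $\wt Y$ a point $y(\wt Y)$ fixed by its stabilizer. Since $H$ is connected, the points on the two sides of any lift of $H$ realize the distance $d$ between the corresponding fixed sets.

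Around a lift of $e_x$ we see a lift of $Y_-$, with point $y$, and the lifts of $Y_+$ on the two sides of a lift of $T_x$, with points $y'$ and $y''$. Both $y'$ and $y''$ are at distance $d$ from $y$. If $d=0$, it follows that adjacent pieces always have the same point, and this point is fixed by $\pi_1(M)$. Hence $d>0$.

The distance from $y'$ to $y''$ depends only on $x$. Declare $x$ to be false if this distance is $2d$, and true otherwise. We check that this assignment satisfies each clause $C$.

Let $\wt Y$ be a lift of the manifold $Y_\pm$ that contains $Z_C$. Label each lift of $H$ in $\del\wt Y$ by the first edge of the segment from $y(\wt Y)$ to the point on its other side. The labels are not all equal, since otherwise the stabilizer of $\wt Y$ would fix the common label, contrary to the definition of $d$. By Claim~\ref{clm:Y}~(2), the preimage of $H_C$ in $\wt Y$ is connected. So two lifts of $H$ with different labels are adjacent to the same lift of a slot of $C$. Let $x$ be the variable of that slot.

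If $C$ is negative, then the segments $[y,y']$ and $[y,y'']$ start with different edges. So the distance from $y'$ to $y''$ is $2d$, and $x$ is false.

If $C$ is positive, the lifted slot is a lift of $T_x$, with $y'=y(\wt Y)$ on one side and $y''$ on the other. Suppose that $x$ is false. Then across each adjacent lift of $H$ we find the midpoint of $[y',y'']$, so all their labels agree. This is a contradiction, so $x$ is true. In both cases $C$ is satisfied.
\end{proof}

By Claims~\ref{clm:yes} and~\ref{clm:no}, the manifold $M$ is Haken if $\Phi$ is satisfiable, and $\pi_1(M)$ has property FA otherwise. In the second case every sphere in $M$ separates and has a simply connected side, so $M$ is irreducible by the Poincar\'e conjecture~\cite{MT}.

If $\pi_1(M)$ mapped onto $\mathbb Z$, it would act on a line by translations with no fixed point. Every nonempty fixed set would be the whole line, contradicting Claim~\ref{clm:no}. So $M$ is a rational homology sphere.

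Finally, an incompressible torus would give an action with no fixed point and with abelian edge stabilizers. By Claim~\ref{clm:no}, $\Phi$ would be satisfiable and $\pi_1(H)$ would fix the bridge between the two fixed sets. By Claim~\ref{clm:yes} this subgroup is not abelian. So $M$ is atoroidal, and Theorem~\ref{thm:reduction} is proved.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:NP}

Theorem~\ref{thm:reduction} gives the hardness statements, so it remains to show that largeness is in NP. We use the following results, where $t$ is the number of tetrahedra.

\begin{enumerate}
\item[(a)] The coordinates of vertex normal surfaces have $O(t)$ digits~\cite{HLP}. Connectedness, orientability and genus of a normal surface can be computed from its coordinates in polynomial time~\cite{AHT}.
\item[(b)] A triangulation of a closed reducible manifold contains a normal sphere that is not a vertex link and is a vertex surface or twice one. Crushing any normal sphere that is not a vertex link takes polynomial time and reduces $t$. It changes the manifold only by undoing connected sums and deleting components homeomorphic to $S^3$, $\mathbb{RP}^3$, $L(3,1)$ or $S^2\times S^1$; see~\cite{JR,Burton}.
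\item[(c)] A simplicial triangulation of a closed Haken manifold contains a connected two-sided incompressible normal surface of positive genus that is a vertex surface or twice one~\cite{JO,JT}.
\item[(d)] Deciding whether a compact orientable triangulated 3-manifold has incompressible boundary is in NP~\cite{Lackenby}.
\end{enumerate}

We cannot apply~(d) directly to the complement of the surface in~(c), whose genus may be exponential in $t$. However, nearly all of this genus lies in parallel families, where it can be discarded.

\begin{lemma}
\label{lem:genus}
Let $V=V_0\cup_A(R\times I)$, where $R$ is an orientable surface of positive genus with one boundary circle and $A=\del R\times I$ is an annulus in $\del V_0$. Whether $\del V$ is incompressible does not depend on the genus of $R$.
\end{lemma}

\begin{proof}
Suppose first that $A$ is $\pi_1$-injective in $V_0$. We show that $\del V$ is incompressible exactly when no essential disk in $V_0$ meets $A$ in at most one arc. One direction is Lemma~\ref{lem:glue}. For the other, let $D$ be such a disk. If $D$ can be isotoped off $A$, then it is essential in $V$. Otherwise it meets $A$ in a spanning arc. Joining two parallel copies of $D$ by the rectangle over a nonseparating arc of $R$ then gives an essential disk in $V$.

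Now suppose that the core of $A$ bounds a disk in $V_0$, and let $V_1$ be $V_0$ cut along it. Then $V$ is obtained by attaching $\widehat R\times I$ to $V_1$ along two disks, where $\widehat R$ is $R$ capped off. Both circles of $\del A$ bound disks in $V$. So $\del V$ is compressible unless both bound disks in $\del V_0\setminus\operatorname{int}A$. Suppose that they do. For the two components of $\del V$ that meet $R\times\del I$, the fundamental group then maps isomorphically to the free factor $\pi_1(\widehat R)$. Every other component is $\pi_1$-injective in $V$ exactly when it is so in $V_1$. None of these conditions involves the genus of $R$.
\end{proof}

Let $M$ be large. A closed manifold is large exactly when one of its connected summands is. The certificate begins with at most $t$ spheres as in~(b), together with a choice of component after each crushing, leading to a large irreducible summand. The verifier checks the spheres using~(a). It need not check irreducibility, since the result is a summand of $M$ in any case. Replace $M$ by this summand, subdivide twice barycentrically, and let $t$ be the new number of tetrahedra. The certificate next gives a surface $F$ as in~(c), and the verifier checks that $F$ is connected, orientable and of positive genus.

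Let $V$ be $M$ cut along $F$. Following~\cite{IKR}, use a neighborhood of the 1-skeleton to divide $F$ into truncated normal disks and small disks transverse to the edges. These faces fall into parallel families, at most five in each tetrahedron and one along each edge. The regions between consecutive faces of a family form an $I$-bundle over a compact surface. The rest of $V$ meets $F$ only in outermost faces. It has a cell structure with $O(t)$ cells, and it meets the bundle in vertical annuli.

The orbit counting algorithm of~\cite{AHT} determines this decomposition in polynomial time; see~\cite[Section~9]{Lackenby}. For each component of the bundle it gives the genus and orientability of the base and the location of the vertical annuli. Applied to the horizontal boundary, it also tells which boundary circles of these annuli lie on the same side. Together with the orientation of $M$, these data determine the gluing.

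A component of the bundle with closed base is a component of $V$ with incompressible boundary, and we discard it. In every other base that contains a one-holed torus, choose an orientable subsurface of maximal genus with one boundary circle, and replace it by a one-holed torus. Call the resulting manifold $V'$. Its bases have bounded genus and $O(t)$ boundary edges in total, so the verifier can triangulate $V'$ in polynomial time.

By Lemma~\ref{lem:genus}, $\del V'$ is incompressible exactly when $\del V$ is, that is, exactly when $F$ is incompressible. The certificate ends with the certificates given by~(d) for the components of $V'$. Every large manifold therefore has a certificate of polynomial size, and any accepted certificate exhibits an incompressible surface of positive genus in a summand. This proves Theorem~\ref{thm:main}.

\end{document}
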